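\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calH}{\mathcal H}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathrm{pp}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title[Bound states for smooth quasi-periodic operators]{Existence of Bound States for Smooth Quasi-Periodic\\ Jacobi and CMV Matrices via Avoided Crossings}
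\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one-frequency Jacobi matrices with arbitrary smooth coefficients and an arbitrary Diophantine frequency. On every energy interval where the Lyapunov exponent is positive, we prove that eigenvalues with exponentially decaying eigenfunctions are dense in the spectrum for almost every phase. No analyticity, transversality, symmetry, or largeness is assumed. We also prove that such an operator can be almost surely purely singular continuous only where its spectrum has zero Lebesgue measure. The results apply to Schr\"odinger operators, and we give a version for split-step quantum walks with real coins.
\end{abstract}

\maketitle

\textbf{Keywords.} point spectrum, Lyapunov exponent, resonances, quasi-periodicity, Jacobi matrices, CMV matrices, quantum walks
\medskip

\textbf{MSC 2020 Classifications. Primary:} 47B36 \textbf{Secondary:} 47A10, 47B93, 81Q10

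\section{Introduction}

A positive Lyapunov exponent is commonly read as a sign of localization, although it does not by itself produce a single eigenvalue. For quasi-periodic operators, two classical mechanisms remove all bound states while the exponent stays positive. Near repetitions do so for Liouville frequencies \cite{Go,AS}. Near reflections do so for a generic set of phases of measure zero. The second mechanism was found by Jitomirskaya--Simon \cite{JS}, and Cedzich--Fillman \cite{CF} established it for CMV matrices and quantum walks. Both mechanisms need exceptional parameters. This leaves the question of whether anything can remove the bound states when the frequency is Diophantine and the phase is typical. We show that for smooth one-frequency Jacobi matrices nothing can, not even locally in the energy.

Earlier constructions of bound states need additional structure. For analytic potentials, Bourgain--Goldstein \cite{BG} proved localization in the regime of positive exponents for almost every frequency. Every Diophantine frequency was treated by Jitomirskaya \cite{J} for the almost Mathieu operator, by Cao--Shi--Zhang \cite{CSZ} for large analytic potentials, and in the recent preprint \cite{P1} for the analytic supercritical regime. Outside the analytic class, there are results at large coupling for cosine-like potentials \cite{Sin,FSW,FV}, for Gevrey potentials with a transversality condition \cite{E,K}, and for typical variations of a smooth potential \cite{Ch}. Jitomirskaya--Levi--Stoiber \cite{JLS} point out that transversality enters all general localization proofs known to them for smooth potentials. They remove it for monotone potentials, which are necessarily discontinuous on the circle. The analytic machinery does not extend to all smooth potentials; for instance, the Lyapunov exponent can be discontinuous there \cite{WY,XZ}.

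The main obstacle is that two eigenvalue branches, viewed as functions of the phase, may be nearly exact translates of one another along the orbit. No removal of a small set of phases or energies eliminates such a resonance. Our approach is to count the branches that pass through a given energy interval, and to work in an interval where this number is as small as possible. If two branches resonate, we follow them until they meet a branch of the opposite slope. The resulting avoided crossing involves at least three branches, and it contains a smaller interval through which fewer branches pass, but still at least one. Hence persistent resonances cannot occur in a minimal interval, and eigenfunctions can be constructed there.

Avoided crossings of two branches with opposite slopes are the mechanism of gap formation in the work of Sinai \cite{Sin} and Goldstein--Schlag \cite{GS}; see also \cite{FV,HSY}. Our first step, which covers the resonant phases at almost every energy by a controlled number of arcs, has a counterpart in the recent work \cite{P2} on Cantor spectrum.
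\medskip

Section~\ref{sec:results} contains the statements and Section~\ref{sec:proofs} the proofs. A proposition on the measure of the spectrum is proved in the appendix.

\section{Results}\label{sec:results}

\subsection{General Results}

Let $\bbT=\bbR/\bbZ$, and write $\|x\|$ for the distance from $x\in\bbT$ to $0$. Throughout, $\omega$ is \emph{Diophantine}: there are $\gamma>0$ and $A\ge1$ with
\begin{equation}\label{eq:DC}
\|m\omega\|\ge\gamma|m|^{-A},\qquad m\in\bbZ\setminus\{0\}.
\end{equation}
Given $a,b\in C^\infty(\bbT,\bbR)$ with $a>0$, put $a_n=a(\theta+n\omega)$ and $b_n=b(\theta+n\omega)$, and define
\[
[H_\theta u](n)=a_nu(n+1)+a_{n-1}u(n-1)+b_nu(n),\qquad u\in\ell^2(\bbZ).
\]
Schr\"odinger operators are the case $a\equiv1$. The spectrum $\Sigma$ of $H_\theta$ does not depend on $\theta$. The closure of the set of eigenvalues equals a fixed set $\Sigma_\pp$ for almost every $\theta$.

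If $H_\theta u=Eu$, the vectors $U(n)=(u(n),a_{n-1}u(n-1))^\top$ satisfy
\[
U(n+1)=T(\theta+n\omega,E)U(n),\qquad
T(\theta,E)=\frac1{a(\theta)}\begin{bmatrix}E-b(\theta)&-1\\ a(\theta)^2&0\end{bmatrix}.
\]
Let $T_\Lambda(\theta,E)$ be the ordered product of these matrices over an integer interval $\Lambda$. The \emph{Lyapunov exponent} is $L(E)=\lim\frac1n\int\log\|T_{[1,n]}(\theta,E)\|\,d\theta$.

\begin{theorem}\label{t:main}
Let $I$ be an open interval.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\{E\in\Sigma\cap I:L(E)>0\}$ has positive Lebesgue measure, then so does $\Sigma_\pp\cap I$.
\item If $L>0$ on $\Sigma\cap I$, then for almost every $\theta$, the eigenvalues of $H_\theta$ with exponentially decaying eigenfunctions are dense in $\Sigma\cap I$. In particular, $\Sigma_\pp\cap I=\Sigma\cap I$.
\end{enumerate}
\end{theorem}

Together with Kotani theory, this gives a statement with no hypothesis on the Lyapunov exponent.

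\begin{coro}\label{c:sc}
Suppose that the spectrum of $H_\theta$ in an open interval $I$ is purely singular continuous for almost every $\theta$. Then $\Sigma\cap I$ has zero Lebesgue measure, and $L$ vanishes on a dense $G_\delta$ subset of $\Sigma\cap I$.
\end{coro}

\begin{remark}\mbox{}
\begin{enumerate}[label={\rm(\alph*)}]
\item Theorem~\ref{t:main} fails for some Liouville frequencies \cite{AS}, and ``almost every'' cannot be replaced by ``every'' \cite{JS}. The supercritical almost Mathieu operator shows both.
\item The critical almost Mathieu operator satisfies the hypothesis of Corollary~\ref{c:sc}. The corollary shows that the zero measure of its spectrum is forced by its spectral type.
\item Theorem~\ref{t:main} determines the point spectrum as a set. It does not assert that the spectrum is \emph{pure} point, since we do not exclude an additional singular continuous component.
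\end{enumerate}
\end{remark}

\subsection{Examples and Applications}

Given $f_0,f_1\in C^\infty(\bbT,(-1,1))$, let $\calE_\theta$ be the extended CMV matrix with Verblunsky coefficients
\[
\alpha_{2n}=f_0(\theta+n\omega),\qquad\alpha_{2n-1}=f_1(\theta+n\omega).
\]
These are split-step quantum walks with smooth real coins. Up to a gauge transformation, they include the unitary almost Mathieu operator with couplings in $(0,1)$, for which $f_0$ is constant and $f_1$ is a multiple of the cosine \cite{CF}.

\begin{coro}\label{c:cmv}
Let $I$ be an open arc of the unit circle with $\pm1\notin I$. Suppose that the Lyapunov exponent of $\calE_\theta$ is positive on $\spec\calE_\theta\cap I$. Then for almost every $\theta$, the eigenvalues of $\calE_\theta$ with exponentially decaying eigenfunctions are dense in $\spec\calE_\theta\cap I$.
\end{coro}

If the coefficients are reflection symmetric at some phase, the same walks have no bound states at all for a dense $G_\delta$ set of phases \cite{CF}.

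\section{Proofs of Results}\label{sec:proofs}

\begin{notation}
Except when discussing $\calE_\theta$, we work with real vectors. The standard basis is $\{\mathbf e_n\}$, the density of states measure is $N$, and $H_\theta'=\partial_\theta H_\theta$. Constants $C,c>0$ may depend on $a,b,\omega$ and on fixed data, such as a reference energy or the order of a window. They never depend on the scales, which are always taken sufficiently large. The closed middle third of an interval $J$ is $J^\circ$.

For an integer interval $\Lambda$ and $t\in[0,1]$, let $H^t_\Lambda$ be the restriction of $H_\theta$ to $\Lambda$, with $t$ added to the diagonal at both endpoints. Put
\[
\Delta^t_\Lambda(\theta,E)=|\det(H^t_\Lambda-E)|\Big/\prod_{n\in\Lambda}a_n .
\]
The usual formula for the entries of $T_\Lambda$ gives $\Delta^t_\Lambda\le C\|T_\Lambda\|$.
\end{notation}

We use the following standard facts; see \cite{DF,T}, and \cite{F,DFZ} for (S2) and (S3).
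\begin{enumerate}[label={\rm(S\arabic*)}]
\item The support of $N$ is $\Sigma$. The normalized eigenvalue counting measures of $H^t_\Lambda$ converge weakly to $N$, uniformly in $\theta$ and $t$. The Thouless formula $L(z)=\int\log|x-z|\,dN(x)-\int\log a$ holds.
\item For any $E_0$ and $\eps>0$, we have $\|T_\Lambda(\theta,E)\|\le C_\eps e^{(L(E_0)+\eps)|\Lambda|}$ for all $\theta$, all $\Lambda$, and all $E$ near $E_0$.
\item If $E\in\Sigma$, then $H_\theta u=Eu$ has a bounded nonzero solution for some $\theta$. If $E\in\bbR\setminus\Sigma$, there are solutions $u^\pm$ decaying at $\pm\infty$, and the directions of $U^\pm(0)$ are continuous in $\theta$. Moreover, $N((-\infty,E])\in\pm k\omega+\bbZ$, where $k$ is the degree of the direction of $U^+(0)$ as a map $\bbT\to\mathbb{RP}^1$.
\item The set $\{m\omega:|m|\le n\}$ is $Cn^{-1/A}$-dense. With $k_0=\lceil A\rceil+2$, we have $|\sum_{m=1}^nf(\theta+m\omega)-n\int f|\le C\|f\|_{C^{k_0}}$.
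\end{enumerate}

\subsection{Finite-Volume Estimates}

Define
\[
\nu(E,y)=\int\frac{y^2}{(x-E)^2+y^2}\,dN(x),\qquad\sigma=\frac1{2k_0+2}.
\]

\begin{lemma}\label{l:det}
Let $|\Lambda|=n$, $|E-E_0|\le1/n$, and $\dist(E,\spec H^t_\Lambda)\ge\delta$, where $0<\delta\le\frac12$. Then
\[
\tfrac1n\log\Delta^t_\Lambda(\theta,E)\ge L(E_0)-C\log(1/\delta)\big(\nu(E_0,n^{-\sigma})+n^{-1/2}\big)-o(1),
\]
uniformly in $\theta$, $t$, and bounded $E_0$.
\end{lemma}

\begin{proof}
Let $z=E+iy$ with $y_n:=n^{-\sigma}\le y\le1$. Decoupling $\Lambda$ from its complement is a perturbation of bounded rank. The function $\theta\mapsto\langle\mathbf e_0,(H_\theta-z)^{-1}\mathbf e_0\rangle$ has $C^{k_0}$ norm at most $Cy^{-k_0-1}$. Hence (S4) gives
\begin{equation}\label{eq:trace}
\tr(H^t_\Lambda-z)^{-1}=n\int\frac{dN(x)}{x-z}+O(n^{1/2}).
\end{equation}
By (S1), $\frac1n\log\Delta^t_\Lambda(\theta,z)=L(z)+o(1)$ at $y=1$. Integrating the imaginary part of \eqref{eq:trace} in $y$ gives the same at $y=y_n$. Also $L(E+iy_n)=L(E_0+iy_n)+o(1)\ge L(E_0)-o(1)$.

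It remains to pass from $y=y_n$ to $y=0$. An eigenvalue at distance $d\ge\delta$ from $E$ costs
\[
\tfrac12\log(1+y_n^2/d^2)\le C\log(1/\delta)\,\frac{y_n^2}{d^2+y_n^2}.
\]
By \eqref{eq:trace}, the last fractions sum to at most $Cn\nu(E_0,y_n)+Cn^{1/2}$.
\end{proof}

Call $E_0$ \emph{regular} if $L(E_0)>0$ and $N([E_0-y,E_0+y])=O(y)$. By Lebesgue's differentiation theorem, almost every energy with $L>0$ is regular. Put $\delta_n=\exp(-\log^2n)$.

\begin{lemma}\label{l:green}
Let $E_0$ be regular, $|\Lambda|=n$, $|E-E_0|\le\delta_n$, and $\dist(E,\spec H^t_\Lambda)\ge\delta_n$. If $x$ is an endpoint of $\Lambda$ and $m\in\Lambda$ satisfies $|m-x|\ge n/5$, then $|(H^t_\Lambda-E)^{-1}(m,x)|\le e^{-cn}$.
\end{lemma}

\begin{proof}
Since $\nu(E_0,y)=O(y)$, Lemma~\ref{l:det} gives $\Delta^t_\Lambda\ge e^{(L(E_0)-o(1))n}$. By Cramer's rule, the matrix element is at most $C\|T_{\Lambda'}\|/\Delta^t_\Lambda$ with $|\Lambda'|\le4n/5$. Now apply (S2).
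\end{proof}

\begin{lemma}\label{l:t}
Let $K\ge1$, and suppose $\|u\|\le K\|(H_\theta-E)u\|$ for all $u$ supported in $\Lambda$ and vanishing at its endpoints. Then $\dist(E,\spec H^t_\Lambda)\ge c/(|\Lambda|K^2)$ for some $t\in[0,1]$.
\end{lemma}

\begin{proof}
Let $v$ be a unit eigenvector of $H^t_\Lambda$, and let $\beta^2$ be its mass at the two endpoints. Its eigenvalue has $t$-derivative $\beta^2$. Suppose the eigenvalue is within $1/(2K)$ of $E$. Applying the hypothesis to $v$ with its endpoint values removed gives $1-\beta\le\frac12+CK\beta$, so $\beta\ge c/K$. Thus, for $\delta\le1/(2K)$, each of the $|\Lambda|$ monotone eigenvalue branches spends time at most $C\delta K^2$ within $\delta$ of $E$.
\end{proof}

\begin{lemma}\label{l:sep}
Let $v_1,v_2$ be orthonormal, and suppose $H_\theta v_i=\lambda_iv_i$ on $[-\ell-1,\ell+1]$, where $\ell\ge3D$ and $D$ is large. Suppose both vectors have norm at most $1/10$ outside $[-3D,3D]$, and at most $e^{-D^3}$ outside $[-\ell,\ell]$. Then $|\lambda_1-\lambda_2|\ge e^{-CD}$.
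\end{lemma}

\begin{proof}
By Green's identity, the Wronskian of $v_1$ and $v_2$ at $0$ is at most $|\lambda_1-\lambda_2|+Ce^{-D^3}$. Their initial data at $0$ have norm at least $e^{-CD}$. If $|\lambda_1-\lambda_2|\le e^{-C'D}$ with $C'$ large, these data are almost proportional. Propagating them shows that $v_2$ is within $o(1)$ of a multiple of $v_1$ in $\ell^2[-3D,3D]$. This contradicts orthogonality.
\end{proof}

We will twice need to sort points of $\bbT$ into well-separated classes.

\begin{lemma}\label{l:group}
Let $x_1,\dots,x_q\in\bbT$, and let $D_t$ and $w_t$, $0\le t\le q$, be increasing positive sequences. There are $t<q$, a partition of $\{1,\dots,q\}$ into classes $X$, points $\theta_X\in\bbT$, and integers $|m_i|\le qD_t$ such that
\[
\|\theta_X+m_i\omega-x_i\|\le qw_t\quad(i\in X),\qquad
\|\theta_X-\theta_Y-m\omega\|>w_{t+1}\quad(X\ne Y,\ |m|\le D_{t+1}).
\]
If $\|x_i-x_j-m\omega\|\le w_0$ for some $|m|\le D_0$, then $i$ and $j$ lie in the same class.
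\end{lemma}

\begin{proof}
In the graph $G_t$, join $i$ and $j$ if $\|x_i-x_j-m\omega\|\le w_t$ for some $|m|\le D_t$. The graphs increase, so $G_t$ and $G_{t+1}$ have the same components for some $t<q$. Take these components as classes, let $\theta_X$ be any $x_i$ with $i\in X$, and add along paths in $G_t$.
\end{proof}

\subsection{Atlases and Windows}

An atlas is a complete list of the approximate eigenvectors in an energy interval, valid for all phases at once.

\begin{definition}
Let $J$ be an open interval with $|J|\le1$. Let $s\le|J|/10$ be small, and let $\eps\le s^{10}$. An \emph{atlas} over $J$ with parameters $(\ell,s,\eps)$ consists of finitely many closed arcs $\Theta\subset\bbT$, each with a closed subspace $\calH_\Theta\supset\ell^2[-\ell-1,\ell+1]$ of $\ell^2(\bbZ)$, such that (A1)--(A3) below hold. We write $H^\Theta_\theta$ for the compression of $H_\theta$ to $\calH_\Theta$.
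\begin{enumerate}[label={\rm(A\arabic*)}]
\item The arcs $\Theta+m\omega$, taken over all $\Theta$ and all $|m|\le\ell+1$, are pairwise disjoint.
\item For $\theta\in\Theta$, the spectrum of $H^\Theta_\theta$ in $J$ consists of simple eigenvalues at least $s$ apart. Their unit eigenvectors have norm at most $\eps$ outside $[-\ell,\ell]$. There are no such eigenvalues if $\theta$ is an endpoint of $\Theta$.
\end{enumerate}
Suppose $\theta+m\omega\in\Theta$, and $v$ is a unit eigenvector of $H^\Theta_{\theta+m\omega}$ with eigenvalue $\lambda\in J$. We call $\psi=(\one_{[-\ell,\ell]}v)(\cdot-m)$ a \emph{mode} of $H_\theta$ at the site $m$ with energy $\lambda$. Put $[u]^2=\sum|\langle\psi,u\rangle|^2$, summed over the modes of $H_\theta$ up to sign.
\begin{enumerate}[label={\rm(A\arabic*)},start=3]
\item For all $\theta\in\bbT$, $E\in J^\circ$, and $u\in\ell^2(\bbZ)$, we have $\|u\|\le s^{-1}\big(\|(H_\theta-E)u\|+[u]\big)$.
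\end{enumerate}
The \emph{order} of an energy $E\in J$ is the number of pairs $(\Theta,\theta)$ with $\theta\in\Theta$ and $E\in\spec H^\Theta_\theta$.
\end{definition}

The residual $r=(H_\theta-\lambda)\psi$ of a mode has norm at most $C\eps$. Both $\psi$ and $r$ are supported in $[m-\ell-1,m+\ell+1]$. By (A1), these intervals are disjoint for distinct sites carrying modes. Each site carries at most $C/s$ modes. We have
\begin{equation}\label{eq:id}
(\lambda-E)\langle\psi,u\rangle=\langle\psi,(H_\theta-E)u\rangle-\langle r,u\rangle .
\end{equation}
Apply this to the modes with $|\lambda-E|\ge t$, and absorb the residuals into the left side of (A3). For $E\in J^\circ$ and $\eps^{1/4}\le t\le1$, we obtain
\begin{equation}\label{eq:drop}
\|u\|\le Cs^{-1}\big(t^{-1}\|(H_\theta-E)u\|+[u]_{E,t}\big),
\end{equation}
where $[u]_{E,t}$ involves only the modes with $|\lambda-E|<t$.

\begin{definition}
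A \emph{window} of order $\kappa\ge1$ and size $M$ is an atlas with $\kappa$ arcs $\Theta_1,\dots,\Theta_\kappa$ such that
\[
\ell\le M,\qquad s=1/M,\qquad\eps\le\exp(-\log^2M),
\]
and such that the following holds for each $i$. For $\theta$ in the interior of $\Theta_i$, the operator $H^{\Theta_i}_\theta$ has exactly one eigenvalue $\lambda_i(\theta)$ in $J$. This eigenvalue is at least $1/M$ from the rest of the spectrum, satisfies $|\lambda_i'|\ge1/M$, and ranges over all of $J$. We denote the inverse of $\lambda_i$ by $\phi_i:J\to\Theta_i$.
\end{definition}

Perturbation theory gives $|\lambda_i^{(k)}|\le C_kM^{k-1}$. Hence
\begin{equation}\label{eq:phi}
c\le|\phi_i'|\le M,\qquad|\phi_i^{(k)}|\le C_kM^{3k}\quad(k\ge1).
\end{equation}
For two modes of a window, $\langle\psi,H'_\theta\tilde\psi\rangle$ vanishes if their sites differ. By the Hellmann--Feynman formula, $\langle\psi,H'_\theta\psi\rangle=\lambda_i'+O(\eps)$.

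\begin{lemma}\label{l:window}
Given an atlas, let $\eta\le s^3$ and $M=\eta^{-6}$. Assume $\ell\le M$ and $\eps\le\exp(-\log^2M)$. Call $E\in J^\circ$ \emph{transversal} if every eigenvalue branch satisfies $|\lambda'(\theta)|\ge\eta$ wherever $|\lambda(\theta)-E|\le\eta^4$.
\begin{enumerate}[label={\rm(\alph*)}]
\item The non-transversal energies have measure at most $C\eta/s$.
\item A transversal $E$ has finite order $\kappa$, and $\kappa\ge1$ if $E\in\Sigma$. If $\kappa\ge1$, then restricting the arcs gives a window of order $\kappa$ and size $M$ over $J'=(E-\eta^4,E+\eta^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the endpoint condition in (A2), an arc carrying an eigenvalue within $\eta^4$ of $J^\circ$ has length at least $cs$. Cut these arcs into at most $C\eta^{-2}$ pieces of length at most $\eta^2$. Over each piece there are at most $C/s$ relevant branches, and they satisfy $|\lambda''|\le C/s$. If $|\lambda'|<\eta$ somewhere on a piece, then $|\lambda'|\le2\eta$ on all of it. Such a branch accounts for a set of energies of measure at most $4\eta^3$.

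(b) Consider the components of the sets $\{\theta\in\Theta:\spec H^\Theta_\theta\cap J'\ne\emptyset\}$. Each carries a single branch, which maps it monotonically onto $J'$. Their lengths are at least $c\eta^4$, their closures are disjoint, and their number is $\kappa$. Take these closures as the new arcs. Property (A3) follows from \eqref{eq:drop} with $t=\eta^4/2$. If $\kappa=0$, the same inequality shows that $H_\theta-E$ is invertible.
\end{proof}

\begin{lemma}\label{l:signs}
In a window of large size, the derivatives $\lambda_i'$ do not all have the same sign.
\end{lemma}

\begin{proof}
Suppose they are all positive; the other case is the same. Let $E$ be the center of $J$, and let $P$ be the projection onto the closed span of the modes. Then $\|[H_\theta,P]\|\le C\eps$. Let $u$ lie in the spectral subspace of $H_\theta$ for $J_1=[E-M^{-4},E+M^{-4}]$. Applying (A3) to $(1-P)u$ gives $\|(1-P)u\|\le2M^{-3}\|u\|$. Therefore $\langle u,H'_\theta u\rangle\ge\|u\|^2/(4M)$.

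The functional $\tau(B)=\int\langle\mathbf e_0,B_\theta\mathbf e_0\rangle\,d\theta$ is a trace on covariant families. For a polynomial $F$ we have $\tau(F'(H)H')=\tau(\partial_\theta F(H))=0$. Hence $\tau(g(H)H'g(H))=0$ for every continuous $g$. For real $g$ supported in $J_1$, this trace is at least $\int g^2\,dN/(4M)$. So $\Sigma$ misses the interior of $J_1$. But a mode of energy $E$ shows that $\dist(E,\Sigma)\le C\eps$, a contradiction.
\end{proof}

\subsection{A First Window}

\begin{prop}\label{p:first}
If $\{E\in\Sigma\cap I:L(E)>0\}$ has positive measure, then there are windows over subintervals of $I$ with bounded order and arbitrarily large size.
\end{prop}

\begin{proof}
Let $B_n(E)=\{\theta:\dist(E,\spec H^0_{[1,n]})<3\delta_n\}$. Then $\int|B_n(E)|\,dE\le6n\delta_n$. By Fatou's lemma, we can choose a regular density point $E_0\in I$ of $\Sigma$ such that $|B_n(E_0)|\le Cn\delta_n$ for infinitely many $n$. Fix a large such $n$, and put
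\[
\delta=\delta_n,\qquad B=B_n(E_0),\qquad J=(E_0-\delta,E_0+\delta).
\]
Choose $r=c\delta$ so that $\|H_\theta-H_{\theta'}\|\le\delta$ when $\|\theta-\theta'\|\le r$. Note that $\delta$ is smaller than every power of $1/n$.

\emph{Step 1: The bad phases.} A \emph{box} is an integer interval of length $n$. It is \emph{resonant} if the restriction of $H_\theta$ to it has an eigenvalue at distance less than $2\delta$ from $E_0$. Lemma~\ref{l:green} applies to nonresonant boxes for every $E\in J$. A site is \emph{good} if it lies in a nonresonant box, at distance at least $n/4$ from both endpoints. A phase $\theta$ is \emph{bad} if the site $0$ is not good for $H_\theta$.

If $k+[1,n]$ is resonant, then $B$ contains the arc of radius $r$ about $\theta+k\omega$. So each bad phase determines at least $n/3$ disjoint arcs in $B$. Choose a maximal family $x_1,\dots,x_q$ of bad phases for which all these arcs are disjoint. Then $q\le C$, and every bad phase lies within $2r$ of some $x_i+m\omega$ with $|m|\le n$.

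Apply Lemma~\ref{l:group} with $D_t=n^{5^t}$ and $w_t=(10q)^{t+1}r$. Put $D=(q+1)D_t$ and $R=D^4$. Let $\Theta_X$ be the closed arc of radius $2qw_t\le C\delta$ about $\theta_X$. The arcs $\Theta_X+m\omega$ with $|m|\le3R$ are pairwise disjoint. Every bad phase is interior to one of them with $|m|\le D$. Thus, for $\theta\in\Theta_X$, all sites with $D<|m|\le3R$ are good. If $\theta$ is an endpoint of $\Theta_X$, all sites with $|m|\le3R$ are good.

\emph{Step 2: The atlas.} Since $|B|\le Cnr$, at most $Cn$ boxes in $[-3R,3R]$ are resonant for some $\theta\in\Theta_X$. So there is an interval $\Lambda_X$, with $[-2R,2R]\subset\Lambda_X\subset[-\frac52R,\frac52R]$, whose first and last boxes are nonresonant for all $\theta\in\Theta_X$. Let $\calH_{\Theta_X}=\ell^2(\Lambda_X)$.

Let $v$ be a unit eigenvector on $\Lambda_X$ with eigenvalue in $J$. At each good site $m\in\Lambda_X$, Lemma~\ref{l:green} gives
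\[
|v(m)|\le e^{-cn}\max_{|k-m|\le n}|v(k)|.
\]
Here we use the first or last box when $m$ is within $3n/4$ of an end of $\Lambda_X$. Iterating, $|v(m)|\le e^{-c(|m|-D)}$. At the endpoints of $\Theta_X$ no such $v$ exists. With Lemma~\ref{l:sep}, this proves (A1) and (A2) for the parameters $(R,s,e^{-D^3})$, where $s=e^{-CD}$.

For (A3), let $\theta\in\bbT$, $E\in J^\circ$, and $f=(H_\theta-E)u$. Let $G$ be the set of good sites. Expanding $u$ in a nonresonant box around each good site gives
\[
\|\one_Gu\|\le Cn\big(\delta^{-1}\|f\|+e^{-cn}\|u\|\big).
\]
The other sites are covered by the disjoint intervals $\Lambda=m+\Lambda_X$ with $\theta+m\omega\in\Theta_X$. The two outer neighbors $\partial\Lambda$ of such an interval are good. If $P_\Lambda$ is the spectral projection of $H^0_\Lambda$ for $J$, then
\[
\|\one_\Lambda u\|\le\|P_\Lambda u\|+C\delta^{-1}\big(\|\one_\Lambda f\|+\|\one_{\partial\Lambda}u\|\big).
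\]
Summing squares and absorbing the exponentially small terms gives $\|u\|\le Cn\delta^{-2}\|f\|+C[u]$. This implies (A3).

\emph{Step 3: The order.} Suppose $H^{\Theta_X}_\theta$ has $p$ eigenvalues in $J$. On the span of their eigenvectors, $\|(H_{\theta'}-E_0)u\|\le3\delta\|u\|$ whenever $\|\theta'-\theta\|\le r$. An orbit visits this arc with frequency $2r$, at times more than $6R$ apart. Counting eigenvalues in long intervals gives $N([E_0-3\delta,E_0+3\delta])\ge2rp$. Since $E_0$ is regular, $p\le C$.

The integral over $J$ of the order of $E$ is the total variation of the eigenvalue branches in $J$. By the bound on $p$, it is at most $C\sum_X|\Theta_X|\le C\delta$. So the order is bounded, independently of $n$, on nine tenths of $J^\circ$. For large $n$, nine tenths of $J^\circ$ lie in $\Sigma$. Apply Lemma~\ref{l:window} with $\eta=s^3$ at a transversal energy having both properties.
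\end{proof}

\subsection{Clusters}

The next lemma carries a window to a larger scale. Branches that resonate at the new scale are treated together as one class.

\begin{lemma}\label{l:cluster}
Fix $\kappa$ and $Q$. Consider a window over $J$ of order $\kappa$ and size $M\ge M_0(\kappa,Q)$, and let $E_*\in J^\circ$. Let $D\ge M^5$ and $R=D^4\le\delta^{-1}\le M^Q$, and put $\rho=\delta^{6\kappa}$. Suppose that $\{1,\dots,\kappa\}$ is partitioned into classes $X$, with points $\theta_X$ and integers $|m_i|\le D$, such that
\begin{align}
\|\theta_X+m_i\omega-\phi_i(E_*)\|&\le\rho^4&&\text{for }i\in X,\label{eq:in}\\
\|\theta_X-\theta_Y-m\omega\|&\ge\delta&&\text{for }|m|\le10R,\text{ unless }X=Y\text{ and }m=0.\label{eq:out}
\end{align}
Then there is an atlas over $J'=(E_*-\rho^3,E_*+\rho^3)$ with arcs $\Theta_X=[\theta_X-\rho,\theta_X+\rho]$ and parameters $(R,s,e^{-D^3})$. One can take $s=e^{-CD}$ in general, and $s=\rho^4$ if all classes are singletons. Moreover, the following hold for a class $X$ with $p$ elements and $\theta\in\Theta_X$.
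\begin{enumerate}[label={\rm(\alph*)}]
\item The spectrum of $H^{\Theta_X}_\theta$ within $\delta^3/2$ of $E_*$ consists of $p$ simple eigenvalues $\mu_1(\theta)>\dots>\mu_p(\theta)$, at least $s$ apart. They agree up to $C\eps$ with the ordered numbers $\lambda_i(\theta+m_i\omega)$, $i\in X$, where $\eps$ is the parameter of the window. The modes of the window at the sites $m_i$ lie within $C\delta^3$ of the span of their eigenvectors.
\item For $E\in J'$, the function $f_E(\theta)=\prod_{k=1}^p(\mu_k(\theta)-E)$ satisfies $|f_E^{(p)}(\theta)|\ge cM^{-p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\eps$ is smaller than every power of $\delta$. Until Step~4, ``mode'' refers to the given window.

\emph{Step 1: The subspace.} Let $\theta\in\Theta_X$. Each $\phi_i(E_*)$ is at least $c/M$ from the endpoints of $\Theta_i$. By \eqref{eq:in}, $H_\theta$ therefore has $p$ modes at the distinct sites $m_i$, $i\in X$. We call them \emph{inner}. Their energies are within $C\rho$ of $E_*$.

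A mode at a site $m$ with energy within $\delta^2$ of $E_*$ satisfies $\|\theta+m\omega-\phi_i(E_*)\|\le M\delta^2$ for some $i$. By \eqref{eq:in} and \eqref{eq:out}, it follows that
\begin{equation}\label{eq:nonres}
\text{every mode at a site }|m|\le9R\text{ with energy within }\delta^2\text{ of }E_*\text{ is inner.}
\end{equation}
Let $\calH_{\Theta_X}$ be the orthogonal complement of those modes of $H_{\theta_X}$ which have $|m|>9R$ and energy within $\delta^2$ of $E_*$. It contains $\ell^2[-8R,8R]$. Write $H^X_\theta$ for the compression.

By \eqref{eq:id}, $\|(H_{\theta_X}-H^X_{\theta_X})u\|\le C\eps\|u\|$ for $u\in\calH_{\Theta_X}$. Hence \eqref{eq:drop} with $t=\delta^2$ gives
\begin{equation}\label{eq:coer}
\|(H^X_{\theta_X}-E_*)u\|\ge\delta^3\|u\|
\end{equation}
for all $u\in\calH_{\Theta_X}$ orthogonal to the inner modes of $H_{\theta_X}$. Since $\rho\le\delta^6$, the spectral subspace of $H^X_\theta$ for $[E_*-\delta^3/2,E_*+\delta^3/2]$ has dimension at most $p$. The inner modes of $H_\theta$ are $p$ orthogonal approximate eigenvectors with error $C\eps$. So the dimension is $p$, the eigenvalues are as in (a), and the inner modes are within $C\rho\delta^{-3}\le C\delta^3$ of this subspace. Of (a), only the separation remains to be shown.

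\emph{Step 2: Decay.} Let $v$ be a unit eigenvector for one of these eigenvalues $\mu$. Then $(H_\theta-\mu)v=0$ on $[-8R,8R]$. We use an Agmon-type weight. Put
\[
g(m)=M^{-4}\max\{0,\min(|m|-D,\,4R-|m|)\},\qquad y=e^gv.
\]
Commuting $H_\theta$ with $e^g$ gives $\|(H_\theta-E_*)y\|\le C+CM^{-4}\|y\|$. For a mode $\psi$ at the site $m$, let $\|y\|_m$ be the norm of $y$ on $[m-\ell-1,m+\ell+1]$. Since $\ell\le M$,
\[
|\langle\psi,y\rangle|\le e^{g(m)}|\langle\psi,v\rangle|+CM^{-3}\|y\|_m .
\]
If $g(m)>0$, then \eqref{eq:id} and \eqref{eq:nonres} bound the first term by $C\eps\delta^{-2}\|y\|_m$. The first terms with $g(m)=0$ have square sum at most $1$. Thus (A3) gives $\|y\|\le CM+CM^{-2}\|y\|$, and so $\|y\|\le CM$.

This controls $v$ on $|m|\le2R+1$. The tail $\tilde v=\one_{|m|>2R}\,v$ lies in $\calH_{\Theta_X}$ and is orthogonal to the inner modes. The vector $(H^X_\theta-\mu)\tilde v$ consists of boundary terms of size at most $CMe^{-R/M^4}$. So \eqref{eq:coer} gives $\|\tilde v\|\le CM\delta^{-3}e^{-R/M^4}$.

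Since $D/M^4\ge M$ and $R/M^4\ge MD^3$, the vector $v$ has norm at most $1/10$ outside $[-3D,3D]$ and at most $e^{-D^3}$ outside $[-R,R]$. Lemma~\ref{l:sep} now gives the separation. At the endpoints of $\Theta_X$, the inner energies are at least $\rho/(2M)$ from $E_*$, so no $\mu_k$ lies in $J'$. This proves (a) and (A2). Property (A1) follows from \eqref{eq:out}.

\emph{Step 3: Proof of} (b). The Riesz projection onto the $p$ eigenvectors has $k$-th derivative $O(\delta^{-3k})$, and it varies by $O(\delta^3)$ on $\Theta_X$. Projecting a fixed basis and orthonormalizing gives an orthonormal frame $V(\theta)$ of its range with the same derivative bounds. Put $h=V^*(H_\theta-E)V$, so that $f_E=\det h$. Then
\[
\|h\|\le C\rho,\qquad\|h^{(k)}\|\le C\delta^{-3k},\qquad h'=V^*H'_\theta V+O(\rho\delta^{-3}).
\]
By (a), $h'$ is within $C\delta^3$ of a symmetric matrix with eigenvalues $\lambda_i'$, $i\in X$. Hence $|\det h'|\ge cM^{-p}$. In the Leibniz expansion of $(\det h)^{(p)}$, every term other than $p!\det h'$ has an undifferentiated column. These terms are $O(\rho\delta^{-3p})=O(\delta^{3\kappa})$, which proves (b).

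\emph{Step 4: Proof of} (A3). Let $\theta\in\bbT$ and $E\in(J')^\circ$. Apply \eqref{eq:drop} for the window, at $E_*$ and with $t=\rho^2$. Since $|E-E_*|\le\rho^3$, we get
\[
\|u\|\le CM\big(\rho^{-2}\|(H_\theta-E)u\|+[u]_{E_*,\rho^2}\big).
\]
A mode at a site $m$ that occurs here has $\theta+(m-m_i)\omega\in\Theta_X$ for some $X$ and $i\in X$. So it is a translate of an inner mode. By (a), we may replace these modes by the translates of the $p$ truncated eigenvectors. The cost is a constant factor and an error $CM\delta^3\|u\|$, which is absorbed. Eigenvectors with eigenvalue outside $J'$ are removed by \eqref{eq:id}, with divisor at least $\rho^3/2$. This gives (A3) with constant $CM\rho^{-3}\le\rho^{-4}\le s^{-1}$.
\end{proof}

\subsection{Lowering the Order}

The following alternative is the central step. Either resonances affect few energies, or the order is not minimal.

\begin{prop}\label{p:alt}
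For each $\kappa$ there is $Q\ge30A$ such that every window over $J$ of order $\kappa$ and sufficiently large size $M$ has one of the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item The set of $E\in J^\circ$ for which $\|\phi_i(E)-\phi_j(E)-m\omega\|<2M^{-Q}$ for some $i\ne j$ and some $|m|\le10M^{20}$ has measure at most $|J^\circ|/M$.
\item Some subinterval of $J$ carries a window of order less than $\kappa$ and size greater than $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $D_t$ and $w_t$ for $0\le t\le\kappa$ by
\[
D_0=M^{30A},\qquad D_{t+1}=D_t^5,\qquad w_\kappa=D_\kappa^{-2A},\qquad w_t=w_{t+1}^{25\kappa}.
\]
Choose an integer $k=k(\kappa,A)$ with $M^{-k}\le w_0$, and put $Q=24k$. Suppose (i) fails.

\emph{Step 1: Two parallel branches.} Cut $J^\circ$ into intervals of length between $M^{-5}$ and $2M^{-5}$. There are one such interval $K$ and one triple $(i,j,m)$ for which $g=\phi_i-\phi_j-m\omega$ satisfies $\|g\|<2M^{-Q}$ on a subset of $K$ of measure at least $M^{-22}|K|$. We regard $g$ as a small real function on $K$. Choose $k$ points of the subset at mutual distances at least $M^{-22}|K|/(2k)$. Lagrange interpolation at these points and \eqref{eq:phi} give
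\[
\sup_K|g|\le C\big(M^{22k-Q}+M^{3k}M^{-5k}\big)\le M^{-k}\le w_0 .
\]
In particular, $\phi_i'$ and $\phi_j'$ have the same sign, since otherwise $|g'|\ge c$.

\emph{Step 2: A third branch.} By Lemma~\ref{l:signs}, some $\phi_l'$ has the opposite sign. Then $\phi_i-\phi_l$ maps $K$ onto an arc of length at least $cM^{-5}$. By (S4), there are $E_*\in K$ and $|m'|\le M^{6A}$ with $\phi_i(E_*)-\phi_l(E_*)=m'\omega$.

Apply Lemma~\ref{l:group} to $\phi_1(E_*),\dots,\phi_\kappa(E_*)$. The indices $i,j,l$ lie in one class $X$; let $p\ge3$ be its cardinality. The hypotheses of Lemma~\ref{l:cluster} hold with $D=\kappa D_t$ and $\delta=w_{t+1}$. Indeed, $\kappa w_t\le\delta^{24\kappa}=\rho^4$ and $10R\le D_{t+1}$, and the case $X=Y$ of \eqref{eq:out} follows from \eqref{eq:DC}. We obtain an atlas over $J'$ with $s=e^{-CD}$.

\emph{Step 3: The avoided crossing.} Let $\mu_1>\dots>\mu_p$ be the branches of the class $X$. Let $E_1=\mu_1(\theta_1)$ be the minimum of $\mu_1$ on $\Theta_X$. At $\theta_X$ all inner energies are within $C\rho^4$ of $E_*$. One of them is increasing and another is decreasing. By Lemma~\ref{l:cluster}(a), it follows that $|E_1-E_*|\le C\rho^4$. So the interval $K'=(E_1-s^{2\kappa},E_1)$ lies in $(J')^\circ$. We claim that for $E\in K'$, the function $f_E$ has at least one and at most $p-1$ zeros in $\Theta_X$.

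Two of the inner energies have slopes of the same sign, so $\mu_2>E_1$ at one endpoint of $\Theta_X$. On the other hand, $\mu_2(\theta_1)\le E_1-s<E$. Hence $f_E$ has a zero.

Now suppose $f_E$ has $p$ distinct zeros $z_1,\dots,z_p$. They come from $\mu_2,\dots,\mu_p$, because $\mu_1>E$ everywhere. These branches are $C$-Lipschitz and are at most $E_1-s$ at $\theta_1$. Hence $|z_q-\theta_1|\ge cs$ for each $q$. By Lemma~\ref{l:cluster}(b) and the interpolation remainder formula,
\[
|f_E(\theta_1)|\ge cM^{-p}\prod_{q=1}^p|\theta_1-z_q|\ge cM^{-p}s^p>s^{2\kappa}.
\]
But $|f_E(\theta_1)|\le|\mu_1(\theta_1)-E|<s^{2\kappa}$. This contradiction proves the claim.

By Lemma~\ref{l:cluster}(b) and Rolle's theorem, every other class $Y$ contributes at most $|Y|$ zeros. So every $E\in K'$ has order between $1$ and $\kappa-1$. Apply Lemma~\ref{l:window} with $\eta=s^{3\kappa}$. Its hypotheses hold because $\log(1/\eta)$ is a constant multiple of $D$. The non-transversal energies have measure at most $Cs^{3\kappa-1}<|K'|$. Any transversal $E\in K'$ gives (ii).
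\end{proof}

\subsection{Construction of Eigenfunctions}

\begin{prop}\label{p:eig}
Suppose $\{E\in\Sigma\cap I:L(E)>0\}$ has positive measure. Then there is a set $S\subset I$ of positive measure such that each $E\in S$ is an eigenvalue of some $H_{\theta(E)}$. If $E$ is regular, the eigenfunction decays exponentially.
\end{prop}

\begin{proof}
By Proposition~\ref{p:first}, there is a least $\kappa$ for which subintervals of $I$ carry windows of order $\kappa$ and arbitrarily large size. Every sufficiently large window of order $\kappa$ in $I$ then has property (i) of Proposition~\ref{p:alt}.

Take such a window. Put $D=M^5$, $R=M^{20}$, $\delta=M^{-Q}$, $\rho=\delta^{6\kappa}$, and $\eta=\rho^{12}$. Tile $J^\circ$, up to a shorter remainder, by closed intervals of length $2\eta^4/3$. Keep a tile if its center $E_*$ satisfies \eqref{eq:out} for singleton classes with $\theta_{\{i\}}=\phi_i(E_*)$. The $\phi_i$ are $M$-Lipschitz, so each rejected tile lies in the set described in (i). Thus the kept tiles cover a fraction at least $1-2/M$ of $J^\circ$.

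For a kept tile, apply Lemma~\ref{l:cluster} with $m_i=0$ and $s=\rho^4$. Each arc carries one branch, which has slope at least $c/M$ in modulus and crosses $E_*$. By Lemma~\ref{l:window}, the tile is the middle third of a new window of order $\kappa$ and size $\eta^{-6}$. The new arcs lie in the arcs $\Theta_{\{i\}}$, which lie in the old arcs. The eigenvector varies by at most $C\rho\delta^{-3}$ on $\Theta_{\{i\}}$. So for $E$ in the tile, the old and new modes at the site $0$ with index $i$ and energy $E$ differ by at most $C\delta^3$, up to sign.

Repeat the construction in each new window. We use a subscript $j$ for the parameters of generation $j$. The sizes satisfy $M_{j+1}=M_j^{C}$ with a fixed $C>1$, so $\prod(1-2/M_j)>0$. Hence the set $S$ of energies lying in an infinite nested sequence of tiles has positive measure. For $E\in S$, the phases $\phi_1(E)$ converge to some $\theta$, and the corresponding modes converge in $\ell^2$ to a unit vector $\psi$. Their residuals tend to zero, so $H_\theta\psi=E\psi$.

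Now let $E$ be regular. In each generation, $\theta\in\Theta_{\{1\}}$. The windows of generation $j$ have $\ell=R_{j-1}$. So \eqref{eq:nonres} and \eqref{eq:drop} give
\[
\|u\|\le CM_j\delta_j^{-2}\|(H_\theta-E)u\|\qquad\text{if $u$ is supported in }R_{j-1}<|m|\le8R_j .
\]
The constant here is at most a fixed power of $R_{j-1}$. Let $|m|$ be large, and let $\Lambda$ be the integer interval between $m/2$ and $3m/2$. Choose $j$ with $R_{j-1}<|m|/2\le R_j$. By Lemma~\ref{l:t}, there is $t$ with $\dist(E,\spec H^t_\Lambda)\ge|m|^{-C}$. The vector $(H^t_\Lambda-E)\one_\Lambda\psi$ is bounded and supported at the endpoints of $\Lambda$. Lemma~\ref{l:green} now gives $|\psi(m)|\le Ce^{-c|m|}$.
\end{proof}

For part (b) of the theorem we need one more fact, which is proved in the appendix. Its counterpart for analytic potentials goes back to Bourgain \cite{B}.

\begin{prop}\label{p:measure}
If $I$ is an open interval that meets $\Sigma$, and $L>0$ on $\Sigma\cap I$, then $|\Sigma\cap I|>0$.
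\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $S$ be as in Proposition~\ref{p:eig}, with unit eigenfunctions $\psi_E$. Since $\ell^2$ is separable, $S$ is a countable union of sets on each of which $\langle\psi_E,\psi_{E'}\rangle\ge\frac12$. On such a set, the identity
\[
(E-E')\langle\psi_E,\psi_{E'}\rangle=\langle\psi_E,(H_{\theta(E)}-H_{\theta(E')})\psi_{E'}\rangle
\]
gives $|E-E'|\le C\|\theta(E)-\theta(E')\|$. Therefore
\begin{equation}\label{eq:null}
\{E\in S:\theta(E)\in Z\}\text{ is a null set whenever }Z\subset\bbT\text{ is a null set.}
\end{equation}
Let $Z$ be the set of phases at which the closure of the eigenvalues differs from $\Sigma_\pp$. Then \eqref{eq:null} shows that almost every $E\in S$ lies in $\Sigma_\pp$. This proves (a).

For (b), let $I'\subset I$ be an open interval with rational endpoints that meets $\Sigma$. By Proposition~\ref{p:measure}, we may apply Proposition~\ref{p:eig} to $I'$. Almost every point of the resulting set $S\subset\Sigma$ is regular. Consider the phases for which $H_\theta$ has an exponentially decaying eigenfunction with eigenvalue in $I'$. They form a $\sigma$-compact set that is invariant under rotation by $\omega$. By \eqref{eq:null} this set is not null, so it has full measure. Intersecting over all $I'$ proves (b).
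\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sc}]
By Kotani's theorem \cite[Chapter~5]{T}, the almost sure absolutely continuous spectrum is the essential closure of $\{L=0\}$. So $\{E\in I:L(E)=0\}$ is null. By Theorem~\ref{t:main}(a), $\{E\in\Sigma\cap I:L(E)>0\}$ is null as well. By Theorem~\ref{t:main}(b), applied to subintervals, the zeros of $L$ are dense in $\Sigma\cap I$. They form a $G_\delta$ set because $L$ is upper semicontinuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cmv}]
Write $\calE_\theta=\calL\calM$. Here $\calL$ and $\calM$ are the direct sums, over even and odd $n$ respectively, of the blocks
\[
\begin{bmatrix}\alpha_n&(1-\alpha_n^2)^{1/2}\\(1-\alpha_n^2)^{1/2}&-\alpha_n\end{bmatrix}\quad\text{on }\ell^2(\{n,n+1\}).
\]
Both factors are self-adjoint involutions, so $\calE_\theta+\calE_\theta^*$ commutes with $\calM$. The vectors
\[
\sqrt{(1+\alpha_{2n-1})/2}\;\mathbf e_{2n-1}+\sqrt{(1-\alpha_{2n-1})/2}\;\mathbf e_{2n}
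\]
form an orthonormal basis of $\ker(\calM-1)$. In this basis, $\calE_\theta+\calE_\theta^*$ is the Jacobi matrix $H_\theta$ given by the Geronimus relations \cite[Section~13.1]{Si}:
\[
a_n^2=(1-\alpha_{2n-1})(1-\alpha_{2n}^2)(1+\alpha_{2n+1}),\qquad
b_n=(1-\alpha_{2n-1})\alpha_{2n}-(1+\alpha_{2n-1})\alpha_{2n-2}.
\]
Its coefficients are smooth functions of $\theta+n\omega$, and $a>0$.

Let $z\in I$. Suppose a sequence $y$ satisfies $\calM y=y$ and $(\calE_\theta+\calE^*_\theta)y=(z+z^{-1})y$. Then $w=(\calE_\theta-z^{-1})y$ satisfies $\calE_\theta w=zw$ and $(1+\calM)w=(z-z^{-1})y$. Both solution spaces are two-dimensional, so $y\mapsto w$ is a bijection. It is given by bounded band matrices in both directions. Hence it preserves polynomial boundedness, square summability, and exponential growth and decay. By Schnol's theorem, the spectra correspond under $z\mapsto z+z^{-1}$. So do the eigenvalues and the positivity of the Lyapunov exponent. The claim follows from Theorem~\ref{t:main}(b).
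\end{proof}

\appendix
\section{Proof of Proposition~\ref{p:measure}}

Suppose $|\Sigma\cap I|=0$. We first show that there are then polynomially large gaps at all scales. We then use these gaps to force uniform growth of the transfer matrices at a point of $\Sigma$, which is impossible.

Since $L$ is upper semicontinuous, $L|_\Sigma$ has a point of continuity $E_0\in\Sigma\cap I$. By the continuity principle for logarithmic potentials \cite[Theorem~3.1.3]{R}, $L$ is then continuous at $E_0$ as a function on $\mathbb C$. Put $L_0=L(E_0)>0$. The function $\nu(E,y)$ increases with $y$, so for $y<y_0$,
\[
L(E+iy_0)-L(E)=\int_0^{y_0}\nu(E,y')\,\frac{dy'}{y'}\ge\nu(E,y)\log(y_0/y).
\]
Hence
\begin{equation}\label{eq:nu}
\nu(E,y)\log(1/y)\to0\qquad\text{as }(E,y)\to(E_0,0).
\end{equation}
If $\dist(E,\Sigma)\ge\eta$ with $\eta\le1$, applying $H_\theta-E$ to a decaying solution cut off at $x$ gives
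\begin{equation}\label{eq:weyl}
\|U^\pm(y)\|\le C\eta^{-1}\|U^\pm(x)\|\qquad\text{for }\pm(y-x)\ge0 .
\end{equation}

\emph{Step 1: Counting gaps.} Let $E$ be near $E_0$ with $\dist(E,\Sigma)\ge\eta$, where $\eta$ is small. Put $n=\lceil\eta^{-1/4}\rceil$ and $\Lambda=[0,n)$. By Lemma~\ref{l:t}, for each $\theta$ there is $t$ with $\dist(E,\spec H^t_\Lambda)\ge n^{-10}$. Lemma~\ref{l:det}, with reference energy $E$, and \eqref{eq:nu} give $\Delta^t_\Lambda\ge e^{L_0n/2}$.

For the moment, replace $a$ and $b$ by trigonometric polynomials of degree $n$ that approximate them within $n^{-12}$. This changes $\Delta^t_\Lambda$ by a bounded factor. It keeps $E$ at distance at least $\eta/2$ from the spectrum, and it does not change $N((-\infty,E])$. Now $\|T_\Lambda(\theta,E)\|\ge e^{cn}$ for all $\theta$. By \eqref{eq:weyl}, the direction of $U^+(0)$ is uniformly close to the most contracted direction of $T_\Lambda$, so the two have the same degree. Let $g_{ij}$ be the entries of $T_\Lambda^*T_\Lambda$. Up to sign, this degree is the winding number of
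\[
(g_{11}-g_{22}+2ig_{12})\prod_{m\in\Lambda}a_m^2 .
\]
This is a nonvanishing trigonometric polynomial of degree at most $Cn^2$. By (S3), $N((-\infty,E])\in k\omega+\bbZ$ with $|k|\le Cn^2\le C\eta^{-1/2}$.

Distinct gaps have distinct values of $N((-\infty,E])$. So near $E_0$ there are at most $C\eta^{-1/2}$ gaps of length at least $\eta$. Summing dyadically, the shorter gaps have total length at most $C\eta^{1/2}$. Take $\eta=d^{5/2}$ and recall that $|\Sigma\cap I|=0$. We find that every interval near $E_0$ of small length $d$ contains a point at distance at least $d^3$ from $\Sigma$.

\emph{Step 2: Nodes.} Let $\Gamma\ge2$ be a large constant, chosen below. For large $j$, put $d_j=\exp(-\Gamma^j)$ and $n_j=\lceil10\Gamma^j/L_0\rceil$. By Step~1, there are $E_j^\pm$ with
\[
d_j\le\pm(E_j^\pm-E_0)\le2d_j,\qquad\dist(E_j^\pm,\Sigma)\ge d_j^3 .
\]
Let $W_j=(E_j^-,E_j^+)$. Since $L(E_0)$ is finite, the Thouless formula gives $\sum_j\Gamma^jN(W_j)<\infty$.

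We count states in $W_j$ by relative oscillation, as in \cite{GST,T}. Lift the action of $T(\theta,E)$ on directions to angles in $\bbR$, continuously in $(\theta,E)$ and oriented so that the lift is nondecreasing in $E$. Let $\varphi(x)$ be the lifted angle of $U^-(x)$ at the energy $E_j^+$. Let $\chi(x)$ be that of $U^+(x)$ at the energy $E_j^-$. The integer $\zeta(x)=\lfloor(\varphi(x)-\chi(x))/\pi\rfloor$ is nondecreasing in $x$. We call $\zeta(y)-\zeta(x)$ the number of \emph{$j$-nodes} in $[x,y)$. Call a phase $\theta$ \emph{$j$-clear} if
\[
\|T_{[-n_j,n_j)}(\theta,E_0)\|\ge e^{1.98L_0n_j}.
\]
For large $j$ we have the following three properties.
\begin{enumerate}[label={\rm(N\arabic*)}]
\item The number of eigenvalues of $H^t_\Lambda$ in $W_j$ differs from the number of $j$-nodes in $\Lambda$ by at most an absolute constant. In particular, the mean density of $j$-nodes is $N(W_j)$.
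\item If $[x,y)$ contains no $j$-nodes, then $\|(H_\theta-E_0)u\|\ge d_j\|u\|$ for $u$ supported in $[x+2,y-2)$.
\item If $\theta+x\omega$ and $\theta+y\omega$ are $j$-clear for all $\theta$ in an arc, then the number of $j$-nodes in $[x,y)$ is constant on that arc.
\end{enumerate}

Property (N1) is Sturm oscillation theory. For (N2), restrict $H_\theta$ to $[x,y)$ with the self-adjoint boundary conditions given by the angles $\varphi(x)$ and $\chi(y)$. Let $\vartheta(E)$ be the angle at $y$ obtained by propagating $\varphi(x)$ at energy $E$. The eigenvalues are the solutions of $\vartheta(E)-\chi(y)\in\pi\bbZ$. The integer part of $(\vartheta(E)-\chi(y))/\pi$ is $\zeta(x)$ at $E_j^-$ and $\zeta(y)$ at $E_j^+$. These integers agree and $\vartheta$ is strictly increasing. So $W_j$ contains no eigenvalue, which gives (N2).

For (N3), it suffices to show that $\varphi(0)-\chi(0)\notin\pi\bbZ$ at a $j$-clear phase. For $B_1,B_2\in\mathrm{SL}(2,\bbR)$ and a unit vector $\xi$,
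\begin{equation}\label{eq:sl2}
\|B_2B_1\|\le\|B_2\xi\|\,\|B_1\|+\|B_2\|\,\|B_1^{-1}\xi\|.
\end{equation}
Let $n=n_j$, $B_1=T_{[-n,0)}(\theta,E_j^+)$, and $B_2=T_{[0,n)}(\theta,E_j^-)$. If the two directions coincide, then \eqref{eq:weyl}, \eqref{eq:sl2}, and (S2) give $\|B_2B_1\|\le Cd_j^{-3}e^{1.01L_0n}\le Ce^{1.31L_0n}$. Replacing both energies by $E_0$ changes the product by at most $Cnd_je^{2.02L_0n}\le Cne^{1.92L_0n}$. So $\theta$ is not $j$-clear.

\emph{Step 3: An arc of clear phases.} Put $\beta=L_0/1000$. Choose $j_0$ so large that
\[
\sum_{i\ge j_0}\Gamma^{i+1}N(W_i)\le\beta/100,
\]
and so that the phases which are $i$-clear with strict inequality for all $i\ge j_0$ have measure greater than $0.9$. The latter is possible by Oseledets' theorem. By (S1), there is $j_1>j_0$ such that for all $\theta$, all $t$, and all $|\Lambda|\ge n_{j_1}$,
\begin{equation}\label{eq:trunc}
\sum_{\lambda\in\spec H^t_\Lambda}\log\max(|\lambda-E_0|,d_{j_0})-\sum_{m\in\Lambda}\log a_m\ge(L_0-\beta)|\Lambda|.
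\end{equation}
Let $Y_j$ be the set of $\theta$ such that every phase in $[\theta-r,\theta+r]$ is $i$-clear for all $j_0\le i\le j$. These sets are closed and nested. Fix $r>0$ so small that $|Y_{j_1}|>0.8$. We show by induction that $|Y_j|\ge0.7$ for all $j\ge j_1$.

Suppose this is known up to $j$, and let $j_0\le i\le j$. For $\theta\in Y_i$, let $g_i(\theta)$ be the number of $i$-nodes between the last negative time and the first positive time at which the orbit of $\theta$ visits $Y_i$. Put $g_i=0$ off $Y_i$. By (N1) and the ergodic theorem, $\int g_i=2N(W_i)$. Let $F_j=\sum_{i=j_0}^j\Gamma^{i+1}g_i$. By the maximal ergodic theorem, the set
\[
Z_j=\Big\{\theta:\sum_{|x|\le n}F_j(\theta+x\omega)>\beta(2n+1)\text{ for some }n\ge0\Big\}
\]
has measure less than $0.1$. These sets increase with $j$. It therefore suffices to prove that $Y_j\setminus Z_j\subset Y_{j+1}$ up to a null set, for then $Y_{j+1}\supset Y_{j_1}\setminus Z_j$ up to a null set.

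Let $\theta\in Y_j\setminus Z_j$ and $\|\theta'-\theta\|\le r$. Put $n=n_{j+1}$, and let $q_i$ be the number of $i$-nodes in $[-2n,2n)$ at the phase $\theta'$. By (N3), the number of $i$-nodes between two visits of the orbit of $\theta$ to $Y_i$ is the same at $\theta$ and at $\theta'$. Time $0$ is such a visit. Hence $q_i\le\sum_{|x|\le2n}g_i(\theta+x\omega)$, and
\[
\sum_{i=j_0}^j\Gamma^{i+1}q_i\le5\beta n<\Gamma^{j+1}.
\]
In particular, $q_j=0$. Let $\Lambda=[-n,n)$. By (N2) and Lemma~\ref{l:t}, there is $t$ with $\dist(E_0,\spec H^t_\Lambda)\ge d_j^3$ at the phase $\theta'$.

Now remove the truncation in \eqref{eq:trunc}. An eigenvalue in $W_i\setminus W_{i+1}$ costs at most $\Gamma^{i+1}$. An eigenvalue in $W_j$ costs at most $3\Gamma^j$. By (N1), the total cost is at most
\[
\sum_{i=j_0}^{j-1}(q_i+C)\Gamma^{i+1}+C\Gamma^j\le5\beta n+C\Gamma^j,
\]
with absolute constants. We fix $\Gamma$ so large that this is at most $6\beta n$. Then $\log\Delta^t_\Lambda(\theta',E_0)\ge(2L_0-8\beta)n>1.99L_0n$. So $\theta'$ is $(j+1)$-clear, and the induction is complete.

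\emph{Step 4: Conclusion.} By compactness, some arc of length $2r$ consists of phases that are $j$-clear for all $j\ge j_0$. By (S3) and minimality, this arc contains a phase at which $H_\theta u=E_0u$ has a bounded nonzero solution. At that phase, \eqref{eq:sl2} and (S2) give $\|T_{[-n,n)}(\theta,E_0)\|\le Ce^{1.01L_0n}$ for all $n$. This contradicts $j$-clearness for large $j$. \qed

\end{document}
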